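\documentclass[11pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Parity in the Schinzel hypothesis]{Parity in the Schinzel Hypothesis over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over $\Ff_q[x]$, the Schinzel hypothesis meets an obstruction that comes from the parity of the number of prime factors. For every odd $q$ and separable polynomials of any degree, we show that this parity can be prescribed at an argument whose degree is negligible compared with that of the coefficients. It follows that the M\"obius function changes sign in every interval of length $X^\varepsilon$, and below $|B|^{1+\varepsilon}$ in every reduced class modulo $B$. The main step is that a character modulo a squarefree polynomial $W$ cannot be constant on an interval of length $|W|^\varepsilon$. It rests on an entropy argument and on a rigidity property of additive polynomials.
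\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Schinzel's Hypothesis (H) predicts that irreducible polynomials $P_1,\ldots,P_s\in\Zz[y]$ are simultaneously prime infinitely often, unless some prime divides all the values of their product. Bodin, D\`ebes and Najib \cite{BDN} established its analog for many polynomial rings, such as $\Zz[x]$ and $k[u,x]$. The ring $\Ff_q[x]$, which is the closest to $\Zz$, is not among them. There the local condition reads
\vskip 1mm

\noindent
(*) no prime $\pi\in\Ff_q[x]$ divides $\prod_{i=1}^sP_i(x,M)$ for all $M\in\Ff_q[x]$,
\vskip 1mm

\noindent
and it is not sufficient. Examples of Swan \cite{Swan} and of Conrad, Conrad and Gross \cite{CCG} show that the squarefree values of an inseparable polynomial may all have an even number of prime factors.

For separable polynomials the hypothesis is expected to hold. Sawin and Shusterman proved it for prime pairs \cite{SS1} and for quadratic polynomials \cite{SS2} when $q$ is a large power of an odd prime. Gou, Wang and Xu \cite{GWX} obtained prime pairs for every odd $q>10^{200}$. These proofs require control of the parity when {\it the argument $M$ is much smaller than the coefficients of the polynomials}. This control comes from \'etale cohomology, and only for large $q$.

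We study the parity in that range for every odd $q$ and in every degree. We do not obtain irreducible values, so Hypothesis (H) itself is not proved here.

\subsection{Main result}
For $F\in\Ff_q[x]$, set $\mu(F)=(-1)^k$ if $F$ is squarefree with $k$ prime factors, and $\mu(F)=0$ otherwise. Set also $|F|=q^{\deg F}$.

\begin{theorem}\label{thm:main}
Let $q$ be an odd prime power, $d\geq 1$ and $\varepsilon>0$, and let $N\geq N_0(q,d,\varepsilon)$. Let $P_1,\ldots,P_s\in\Ff_q[x,y]$ be of degree $\geq1$ in $y$ and satisfy {\rm (*)}. Assume that their product is separable and of degree $\leq d$ in $y$, and that
\[
\deg_xP_1\leq N,\qquad \deg_xP_i\leq d\quad(i=2,\ldots,s).
\]
Then for all $e_1,\ldots,e_s\in\{\pm1\}$ there is $M\in\Ff_q[x]$ such that
\[
\deg M<\varepsilon N\quad\hbox{and}\quad\mu(P_i(x,M))=e_i\quad(i=1,\ldots,s).
\]
\end{theorem}

The content of the theorem is the bound $\deg M=o(N)$. If $\deg M$ is allowed to be a large multiple of $N$, the periodicity of $\mu$ found in \cite{CCG} is enough. The estimates of \cite{SS1}, \cite{SS2}, \cite{Sawin} reach arguments of degree $\varepsilon N$, and give cancellation there, but they need $q$ to grow as $\varepsilon\to0$. To our knowledge the bound $o(N)$ was not known for any odd $q$, even when $s=d=1$.

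\subsection{Examples}
Take $P_1=A+By$ and $P_2=y$. Condition (*) holds when $A$ and $B$ are coprime, since $q\geq3$. This is the situation of the Dirichlet theorem.

\begin{corollary}\label{cor:dirichlet}
Let $q$ be odd and $\varepsilon>0$. Let $A,B\in\Ff_q[x]$ be coprime, with $\deg A<\deg B$ and $\deg B$ large in terms of $q$ and $\varepsilon$. Then $\mu$ takes both values $\pm1$ on the polynomials $F\equiv A\pmod B$ with $|F|\leq|B|^{1+\varepsilon}$.
\end{corollary}

So the Linnik exponent for the M\"obius function is $1$, which is best possible. The Riemann hypothesis for curves gives the exponent $2$.

The choice $P_1=Q-y$ and $P_2=y$ is the situation of the Goldbach problem.

\begin{corollary}\label{cor:goldbach}
Let $q$ be odd and $\varepsilon>0$. Every $Q\in\Ff_q[x]$ of large degree is a sum $F+G$ with $|G|\leq|Q|^\varepsilon$ and with $\mu(F),\mu(G)\in\{\pm1\}$ prescribed.
\end{corollary}

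In particular $\mu$ changes sign in {\it every} interval of length $X^\varepsilon$ around a polynomial of norm $X$. Over $\Zz$, sign changes of the Liouville function are known in every interval of length $C\sqrt X$ \cite{MR}.

\subsection{Characters on intervals}
Let $\chi$ be a multiplicative character of a finite field $F$, with $\chi(0)=0$, and let $f\in F(X)^\times$. Call the pair $(\chi,f)$ {\it active} if $f$ has a zero or a pole in $\overline F$ whose multiplicity $e$ satisfies $\chi^e\neq1$. Theorem \ref{thm:main} is deduced from the following statement, in which $q$ may be even.

\begin{theorem}\label{thm:char}
Let $q$ be a prime power, $d\geq1$ and $\varepsilon>0$, and let $N\geq N_0(q,d,\varepsilon)$. Let $W\in\Ff_q[x]$ be squarefree of degree $\leq N$. For each prime $\pi\mid W$, let $\chi_\pi$ be a character of $F_\pi=\Ff_q[x]/(\pi)$, and let $f_\pi\in F_\pi[X]$ be a polynomial of degree $\leq d$ that does not vanish on all of $F_\pi$. Assume that the primes for which $(\chi_\pi,f_\pi)$ is active have total degree $\geq\varepsilon N$. Then
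\[
\varphi(u)=\prod_{\pi\mid W}\chi_\pi(f_\pi(u))
\]
takes two distinct nonzero values on the polynomials $u$ of degree $<\varepsilon N$.
\end{theorem}

With $f_\pi=X+A$, this says that a primitive character modulo $W$ takes two distinct nonzero values on every interval of length $|W|^\varepsilon$. For runs of residues in arbitrary position, Burgess's method \cite{Burgess} stops at the exponent $1/4$, and \cite{SS1} reaches the exponent $\varepsilon$ when $q$ is at least of order $\varepsilon^{-2}$. Composite moduli and polynomial arguments are both needed for Theorem \ref{thm:main}.

\subsection{Additive polynomials}
Let $p$ be the characteristic. For an $\Ff_p$-subspace $U$, the product $E_U(X)=\prod_{u\in U}(X+u)$ is additive in $X$. Hence, if a character is constant on a coset of a space $V\supset U$, it is also constant on a coset of $E_U(V)$. One bad interval thus produces many bad subspaces. We exploit this in three steps.
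\vskip 1mm

\noindent
(a) By Weil's bound, the spaces $E_U(V)$ cannot spread over the whole residue ring. So their entropy stops growing as $\dim U$ increases. The polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT} then gives a proper subspace $S$ that is almost stable under many quotients of additive polynomials.
\vskip 1mm

\noindent
(b) These quotients generate a large skew field. We deduce that $S$ almost satisfies a linear equation involving only a few clusters of Frobenius conjugates.
\vskip 1mm

\noindent
(c) An interval satisfies no such equation.
\vskip 1mm

Several ideas are borrowed. The polynomials $E_U$ go back to Ore \cite{Ore}. Ben-Sasson and Kopparty \cite{BK} used them, in another way, to show that certain trace polynomials are not constant on subspaces. The dimension count in (b) is modelled on the sum-product theorem \cite{BKT}. Small prime factors of $W$ are removed by differencing, as in \cite{GR}. The passage from $\mu$ to characters is that of \cite{CCG} and \cite{SS2}.
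\vskip 2mm

\noindent
{\bf Final note.} To reach primes along the lines of \cite{SS1}, one would need cancellation in the sums of $\varphi$, and not only a change of value. Our method falls short of this, because it multiplies a power of $N$ values of $\varphi$ together, and such a product does not retain a partial bias. Also, the proof gives no explicit value of $N_0$.
\vskip 1.5mm

In \S\ref{sec:strategy} we state the key proposition and split it into two halves. They are proved in \S\ref{sec:entropy} and \S\ref{sec:ore}. Theorems \ref{thm:char} and \ref{thm:main} follow in \S\ref{sec:proofs}.

\section{General strategy}\label{sec:strategy}

We argue by contradiction, with sequences of counterexamples. Every object depends on the index of the sequence, except $q$, $d$ and $\varepsilon$, which are fixed. We fix a nonprincipal ultrafilter on the indices. Assertions are meant to hold on a set of the ultrafilter, and limits are taken along it. Note that if a bound $o(n)$ holds for every sequence of elements of some finite sets, then it holds uniformly: apply it to the worst element of each set.

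Unless otherwise stated, subspaces, dimensions and ranks are over $\Ff_p$. For two subspaces set $\dist(S,S')=\dim\,(S+S')/(S\cap S')$. Write $S\approx S'$ if $\dist(S,S')=o(n)$, and $S\lesssim S'$ if $\dim\,(S+S')/S'=o(n)$.

For an $\Ff_p$-algebra $R$, let $R\{\tau\}$ be the ring of additive polynomials under composition, with $\tau=X^p$. Thus $\tau\lambda=\lambda^p\tau$ for $\lambda\in R$. The {\it degree} of an additive polynomial is its degree in $\tau$. Over a field, a nonzero element of degree $k$ has a kernel of dimension $\leq k$.

We use Weil's bound in the following form. If $(\chi,f)$ is active, $f$ has at most $m$ distinct zeros and poles in $\overline F$, and $\psi$ is any additive character, then
\begin{equation}\label{eq:weil}
\Big|\sum_{y\in F}\chi(f(y))\psi(y)\Big|\leq m\,|F|^{1/2},
\end{equation}
where the poles are omitted from the sum.

Until the end of \S\ref{sec:ore}, $R=F_1\times\cdots\times F_t$ is a reduced quotient of $\Ff_q[x]$, of dimension $n\to\infty$, and $V\subset R$ is a subspace such that:
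\vskip 1mm

\noindent
(V1) the projection of $V$ to each field $F_i$ has dimension $\geq\varepsilon n$;

\noindent
(V2) $xV\lesssim V$ and $\zeta V\lesssim V$, where $\zeta$ generates $\Ff_q$ over $\Ff_p$.
\vskip 1mm

\noindent
In particular $\dim F_i\geq\varepsilon n$ and $t\leq1/\varepsilon$.

\begin{proposition}\label{prop:key}
For $i=1,\ldots,t$, let $\chi_i$ be a character of $F_i$ and let $f_i\in F_i(X)^\times$ be of degree $\leq d$. Assume that $(\chi_1,f_1)$ is active. Then $\varphi(v)=\prod_i\chi_i(f_i(v_i))$ cannot be defined and equal to a nonzero constant on all of $V$.
\end{proposition}

Call a subspace $S\subset R$ {\it stable} if there are a subspace $S_0\subset R$, an integer $j\geq1$ with $j=o(n)$, and a set $\Lc\subset R\{\tau\}$ of monic elements of degree $j$, such that:
\vskip 1mm

\noindent
(S1) $L(S_0)\approx S$, uniformly for $L\in\Lc$;

\noindent
(S2) the image of $\Lc$ in each $F_i\{\tau\}$ has at least $p^{\varepsilon jn/2}$ elements.
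\vskip 1mm

\noindent
A subfield of bounded index in a field $R$ is the model example. Proposition \ref{prop:key} follows from the next two statements.

\begin{proposition}\label{prop:entropy}
If $\varphi$ is a nonzero constant on $V$, there are a stable subspace $S\not\approx R$ and a monic $E\in R\{\tau\}$ of degree $o(n)$ such that $E(V)\lesssim S$.
\end{proposition}

\begin{proposition}\label{prop:ore}
If $S$ is stable and $E(V)\lesssim S$ for some monic $E\in R\{\tau\}$ of degree $o(n)$, then $S\approx R$.
\end{proposition}

\section{The entropy part}\label{sec:entropy}

In this section $\varphi$ is equal to a constant $c\neq0$ on $V$. We denote by $H$ the Shannon entropy in base $p$.

\subsection{Random quotients}
Let $v_1,v_2,\ldots$ be independent and uniform in $V$. Set
\[
E_k(X)=\prod_{a\in\Ff_p^k}(X+a_1v_1+\cdots+a_kv_k).
\]
We have $E_k=(\tau-E_{k-1}(v_k)^{p-1})E_{k-1}$, so $E_k\in R\{\tau\}$ is monic of degree $k$. If $f_i=\gamma\prod_\beta(X-\beta)^{e_\beta}$, set $f_i^{(k)}=\gamma^{p^k}\prod_\beta(X-E_k(\beta))^{e_\beta}$, using the $i$-th component of $E_k$. This lies in $F_i(X)$, has degree $\leq d$, and satisfies
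\[
f_i^{(k)}(E_k(X))=\prod_{a\in\Ff_p^k}f_i(X+a_1v_1+\cdots+a_kv_k).
\]
Therefore
\begin{equation}\label{eq:const}
\prod_i\chi_i\big(f_i^{(k)}(z_i)\big)=c^{p^k}\quad\hbox{for all }z=(z_i)_i\in E_k(V).
\end{equation}

Write $f^{(k)}=(f_i^{(k)})_i$ and define
\[
Z_{k,m}=\big(f^{(k)},E_k(v_{k+1}),\ldots,E_k(v_{k+m})\big),\qquad
h(k,m)=H\big(E_k(v_{k+m+1})\mid Z_{k,m}\big).
\]
The variables $E_k(v_a)$, $a>k$, are exchangeable given $f^{(k)}$. So $h(k,m)$ is nonincreasing in $m$.

\begin{lemma}\label{lem:weil}
If $p^m\geq n^3$ and $k+m=o(n)$, then $h(k,m)\leq(1-\varepsilon/2)n+o(n)$.
\end{lemma}

\begin{proof}
By (V1), with probability $1-O(p^{k+m-\varepsilon n})=1-o(1)$, no nontrivial $\Ff_p$-combination of $v_1,\ldots,v_{k+m}$ has its first component of the form $\beta-\beta'$, with $\beta,\beta'$ zeros or poles of $f_1$ (possibly equal). Let $T$ be the span of $E_k(v_{k+1}),\ldots,E_k(v_{k+m})$. On this event, $T$ projects isomorphically onto a subspace $T_1\subset F_1$ of dimension $m$, the pair $(\chi_1,f_1^{(k)})$ is active, and the translates by $T_1$ of the set of zeros and poles of $f_1^{(k)}$ are disjoint.

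Fix a value of $Z_{k,m}$ with these properties, and fix the components $z_2,\ldots,z_t$ of $z=E_k(v_{k+m+1})$. Apply \eqref{eq:const} on $z+T$. It shows that $z_1$ lies in a set
\[
Y=\{y\in F_1\ :\ \chi_1(f_1^{(k)}(y+w))=c_w\ \hbox{for all}\ w\in T_1\},
\]
where the $c_w$ are fixed numbers of modulus $1$. We have
\[
|Y|\,|T_1|^{2n}\leq\sum_{y\in F_1}\Big|\sum_{w\in T_1}\overline{c_w}\,\chi_1(f_1^{(k)}(y+w))\Big|^{2n},
\]
with terms at poles read as $0$. Expand the right side as a sum over $2n$-tuples of elements of $T_1$. If some $w$ occurs exactly once in a tuple, the sum over $y$ is $O(n|F_1|^{1/2})$ by \eqref{eq:weil}. There are at most $n^{2n}|T_1|^n$ other tuples. Hence
\[
|Y|\leq(n^2/|T_1|)^n|F_1|+O(n|F_1|^{1/2})=O(n|F_1|^{1/2}).
\]
So $z$ takes at most $O(n\,p^n|F_1|^{-1/2})$ values, and the lemma follows.
\end{proof}

\subsection{From entropy to subspaces}
The entropic polynomial Freiman--Ruzsa theorem \cite[Theorem 1.3]{GGMT} has this consequence. Let $z$ be a random variable in $\Ff_p^n$, let $z'$ be an independent copy, and set $\delta=H(z-z')-H(z)$. Then there is a subspace $S$ with
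\begin{equation}\label{eq:pfr}
|\dim S-H(z)|\leq C_p\,\delta,\qquad H(z\bmod S)\leq C_p\,\delta.
\end{equation}
Indeed the theorem gives $S$ such that the Ruzsa distance from $z$ to the uniform variable on $S$ is $O_p(\delta)$, and both left sides are at most twice that distance.

\begin{lemma}\label{lem:pfr}
For $m\geq1$ there is a subspace $S_{k,m}\subset R$, depending only on $Z_{k,m}$, such that
\[
|\Ee\dim S_{k,m}-h(k,m)|\quad\hbox{and}\quad H\big(E_k(v_{k+m+1})\bmod S_{k,m}\mid Z_{k,m}\big)
\]
are both at most $3C_p\,(h(k,m-1)-h(k,m))$.
\end{lemma}

\begin{proof}
Set $w=E_k(v_{k+m})$ and $z=E_k(v_{k+m+1})$. Let $z'$ be a copy of $z$ that is conditionally independent of it given $Z_{k,m}$. Each of the pairs $(z,z')$ and $(z+w,z'+w)$ determines $z-z'$, and together they determine $(z,z',w)$. By submodularity, with all entropies conditioned on $Z_{k,m-1}$,
\[
H(z,z',w)+H(z-z')\leq H(z,z')+H(z+w,z'+w).
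\]
Each of $z$, $z'$, $z+w$, $z'+w$ has conditional entropy $h(k,m-1)$, because $E_k$ is additive. The first term on the left equals $h(k,m-1)+2h(k,m)$. Hence
\[
H(z-z'\mid Z_{k,m})-h(k,m)\leq3\,(h(k,m-1)-h(k,m)).
\]
Apply \eqref{eq:pfr} for each value of $Z_{k,m}$, and average.
\end{proof}

\subsection{Proof of Proposition \ref{prop:entropy}}

\subsubsection{Choice of the parameters}
Set $g=\lceil\log_pn\rceil$ and
\[
\alpha=\inf_{b\geq3}\ \sup_{a\geq0}\ \lim\frac{h(ag,bg)}{n},
\]
where $a$ and $b$ range over fixed integers. By Lemma \ref{lem:weil}, $\alpha\leq1-\varepsilon/2$.

Let $\eta>0$. Choose $b$ for which the supremum is $<\alpha+\eta$. Set $m=bg+1$ and $j=Jg$, with $J=\lceil16b/\varepsilon\rceil$. Then choose $a$ such that $\lim h(ag,(2b+J+2)g)/n>\alpha-\eta$, and set $k=ag$. Finally let $\eta$ tend to $0$ slowly enough. We obtain integers $k,j,m$, all $o(n)$, with $m\to\infty$, $j\geq8m/\varepsilon$, and
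\begin{equation}\label{eq:flat}
\begin{aligned}
&h(k,m-1)\leq\alpha n+o(n),\qquad h(k+j,m-1)\leq\alpha n+o(n),\\
&h(k,2m+j)\geq\alpha n-o(n).
\end{aligned}
\end{equation}

\subsubsection{Two levels}
Write $E_{k+j}=LE_k$. Here $L$ is monic of degree $j$ and is determined by $E_k(v_{k+1}),\ldots,E_k(v_{k+j})$, which are among its roots. Take $2m+1$ further independent uniform elements $w_1,\ldots,w_m,w'_1,\ldots,w'_m,v$ of $V$. Set $z=E_k(v)$ and
\[
Z=\big(f^{(k)},(E_k(w_a))_a\big),\qquad Z'=\big(f^{(k+j)},(E_{k+j}(w'_a))_a\big),\qquad Z''=(Z,Z',L).
\]
Then $Z''$ is a function of $f^{(k)}$ and of the images under $E_k$ of $2m+j$ of our random elements. So $H(z\mid Z'')\geq\alpha n-o(n)$ by \eqref{eq:flat}. Since $\dim\ker L=o(n)$, we also get
\[
h(k+j,m)=H(Lz\mid Z')\geq H(Lz\mid Z'')\geq\alpha n-o(n).
\]
Hence $h(k,m-1)$, $h(k,m)$, $h(k+j,m-1)$ and $h(k+j,m)$ are all $\alpha n+o(n)$. Lemma \ref{lem:pfr} provides subspaces $S_0$, depending on $Z$, and $S$, depending on $Z'$, both of expected dimension $\alpha n+o(n)$, with
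\begin{equation}\label{eq:small}
H(z\bmod S_0\mid Z)=o(n),\qquad H(Lz\bmod S\mid Z')=o(n).
\end{equation}

Set $S_1=S_0\cap L^{-1}(S)$. By \eqref{eq:small}, $H(z\bmod S_1\mid Z'')=o(n)$. Therefore
\[
\Ee\dim S_1\geq H(z\mid Z'')-o(n)\geq\alpha n-o(n).
\]
As $S_1\subset S_0$ and $L(S_1)\subset S$, this gives $\Ee\dist(L(S_0),S)=o(n)$.

Given all the variables other than $v$, the element $Lz$ is uniform in $E_{k+j}(V)$. So \eqref{eq:small} also gives $\Ee\dim\,(E_{k+j}(V)+S)/S=o(n)$. By Markov's inequality there is an event $\mathcal G$ of probability $1-o(1)$ on which, uniformly,
\[
L(S_0)\approx S\quad\hbox{and}\quad E_{k+j}(V)\lesssim S.
\]

\subsubsection{Fixing the subspaces}
The pair $(Z,Z')$ takes at most $p^{(2m+4d+4)n}$ values. So the values of probability $<p^{-3mn}$ have total probability $o(1)$. Moreover $\dim S\leq(1-\varepsilon/4)n$ with probability at least $\varepsilon/4-o(1)$. We can thus fix a value of $(Z,Z')$, of probability $\geq p^{-3mn}$, for which $\dim S\leq(1-\varepsilon/4)n$ and $\mathcal G$ has conditional probability $\geq1/2$.

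This fixes $S_0$ and $S$. Let $\Lc$ be the set of values of $L$ on the corresponding part of $\mathcal G$, and let $E$ be any value of $E_{k+j}$ there. It remains to check (S2). Given $E_k$, the $i$-th components of $E_k(v_{k+1}),\ldots,E_k(v_{k+j})$ are independent and uniform in a space of dimension $\geq\varepsilon n-k$. They are roots of the $i$-th component of $L$, which has at most $p^j$ roots. So each value of that component has probability $\leq p^{-j(\varepsilon n-k-j)}$. The image of $\Lc$ in $F_i\{\tau\}$ thus has at least
\[
\tfrac12\,p^{-3mn}\,p^{j(\varepsilon n-k-j)}\geq p^{\varepsilon jn/2}
\]
elements.\qed

\section{The Ore side}\label{sec:ore}

\subsection{Basics on Ore fractions}
Let $F$ be a perfect field of characteristic $p$. The ring $F\{\tau\}$ is Euclidean on both sides, and has a skew field of fractions $F(\tau)$ \cite{Ore}. The {\it order} of $P^{-1}Q$ is $\deg Q-\deg P$. The {\it height} of a fraction is the least value of $\max(\deg P,\deg Q)$ over its expressions $P^{-1}Q$. Two nonzero polynomials $P,P'$ have a common left multiple of degree $\leq\deg P+\deg P'$. So the height of a sum or of a product is at most the sum of the heights. The height is unchanged by inversion.

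Let $D_i$ be the set of sequences of elements of $F_i(\tau)$ of height $o(n)$, taken modulo the ultrafilter. It is a skew field. Set $D=D_1\times\cdots\times D_t$. Define $\overline D$ as $D_i$, with $\Omega=\overline{\Ff}_p$ in place of $F_i$.

If $P\in R\{\tau\}$ has degree $o(n)$ and no zero component, then its kernel on $R$ has dimension $o(n)$. So $P$ is invertible in the ring of sequences of endomorphisms of $R$ modulo those of rank $o(n)$. Hence $D$ maps to that ring. In particular $aS$ is well defined up to $\approx$, for $a\in D$ and a subspace $S$. The same holds for matrices over $D$ and subspaces of $R^r$, with $r$ fixed.

\subsection{Almost invariant subspaces}
The next lemma is a quantitative form of a known principle; see \cite{Wagner} and \cite{KP}.

\begin{lemma}\label{lem:inv}
Let a finite group $\Gamma$ act on a vector space over any field. Let $\mathcal X$ be a family of subspaces at finite distance from each other, closed under $\Gamma$, sums and intersections. If $X\in\mathcal X$ satisfies $\dist(X,\gamma X)\leq\delta$ for all $\gamma\in\Gamma$, then some $\Gamma$-invariant $X_0\in\mathcal X$ satisfies $\dist(X_0,X)\leq\delta$.
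\end{lemma}

\begin{proof}
Let $\Phi(Y)$ be the mean of $\dist(Y,\gamma X)$ over $\gamma\in\Gamma$. With dimensions measured relative to $X$, we have $\dist(Y,X')=2\dim(Y+X')-\dim Y-\dim X'$. Since $(Y\cap Y')+X'\subset(Y+X')\cap(Y'+X')$, it follows that
\[
\Phi(Y+Y')+\Phi(Y\cap Y')\leq\Phi(Y)+\Phi(Y').
\]
So a sum of minimizers of $\Phi$ on $\mathcal X$ is a minimizer. The sum $X_0$ of the translates of one minimizer is invariant, and $\dist(X_0,X)=\Phi(X_0)\leq\Phi(X)\leq\delta$.
\end{proof}

\begin{lemma}\label{lem:conj}
Let $\Gamma\subset{\rm GL}_r(F(\tau))$ be a finite group whose matrices have entries of height $\leq\Delta$. There is $B\in{\rm GL}_r(F(\tau))$, with entries of height $\leq4r^2\Delta$, such that $B\Gamma B^{-1}\subset{\rm M}_r(F\{\tau\})$.
\end{lemma}

\begin{proof}
Let $\Lambda=F\{\tau\}^r$ be the left module of rows. In this proof dimensions are over $F$. For $\gamma\in\Gamma$, each row of $\gamma$ is sent into $\Lambda$ by a nonzero polynomial of degree $\leq r\Delta$. So $\dim\,(\Lambda+\Lambda\gamma)/\Lambda\leq r^2\Delta$. The same holds for $\gamma^{-1}$, whence $\dist(\Lambda,\Lambda\gamma)\leq\delta=2r^2\Delta$. By Lemma \ref{lem:inv} there is a $\Gamma$-invariant left $F\{\tau\}$-module $\Lambda_0\subset F(\tau)^r$ with $\dist(\Lambda_0,\Lambda)\leq\delta$.

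Each element of $\Lambda_0$ is sent into $\Lambda$ by a nonzero polynomial of degree $\leq\delta$. Likewise each standard basis vector $e_a$ has a nonzero multiple $P_ae_a\in\Lambda_0$ with $\deg P_a\leq\delta$. Finitely generated submodules of $F(\tau)$ are cyclic, so $\Lambda_0$ has a triangular basis. Its $a$-th diagonal entry has order $\leq\delta$, since $P_a$ is a left multiple of it. Subtracting multiples of the $P_ae_a$, we make all the other entries of order $\leq\delta$ too. All entries then have height $\leq2\delta$. Take for $B$ the matrix with these rows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:ore}}
Assume that $S\not\approx R$.

\subsubsection{The stabilizer}
Consider the ring $A=\{a\in D:aS\lesssim S\}$. Let $a\in A$, and let $e\in D$ be the idempotent with the same nonzero components as $a$. We have $aS\lesssim S\cap eR\subset eS$, while $\dim aS=\dim eS+o(n)$. So $aS\approx S\cap eR\approx eS$. Hence $A$ contains $e$, as well as the inverse of $a$ in $eD$.

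It follows that $eA$ is a skew field for each minimal idempotent $e$ of $A$, and that $S\approx\bigoplus_eeS$. For one of these idempotents, $eS\not\approx eR$. We project all the data to $eR$, keeping the same value of $n$. Conditions (V1), (V2), (S1), (S2) are preserved. So we may assume that $A$ is a skew field, with now $\dim R\leq n$.

\subsubsection{A second action of $R$}
Fix $L_0\in\Lc$. By (S1), all sequences $(L-L')L_0^{-1}$ with $L,L'\in\Lc$ lie in $A$. Let $A_0\subset A$ be the skew field that they generate. Let $\mathbf R\subset D$ be the ring of sequences of elements of $R$.

Fix an integer $r_0>4/\varepsilon$ and let $\lambda_1,\ldots,\lambda_{r_0}\in\mathbf R$. The sums $\sum_a\lambda_aL_a$ with $L_a\in\Lc$ take at most $p^{(j+1)n}$ values. This is less than $|\Lc|^{r_0}$ by (S2), so two of these sums coincide. Subtract them and multiply on the right by $L_0^{-1}$. We find that the $\lambda_a$ are right linearly dependent over $A_0$. So the right $A_0$-span of $\mathbf R$ in $D$ has a finite basis $\lambda_1,\ldots,\lambda_r\in\mathbf R$. The formula
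\[
\lambda\lambda_b=\sum_{a=1}^r\lambda_a\,\rho_{ab}(\lambda)
\]
defines a unital ring homomorphism $\rho:\mathbf R\to{\rm M}_r(A_0)$.

This homomorphism exists index by index. Indeed, there is a fixed $\kappa$ such that every element of $R$ is a right linear combination of $\lambda_1,\ldots,\lambda_r$ whose coefficients are obtained from $1$ and the $(L-L')L_0^{-1}$ by at most $\kappa$ ring operations and inversions. Otherwise we could choose, at each index, an element needing a number of operations that tends to infinity (or having no such expression), and this sequence would not lie in the span. Choosing such expressions, we get maps
\[
\rho:R\longrightarrow\prod_i{\rm M}_r(F_i(\tau)).
\]
They are ring homomorphisms, since a sequence of counterexamples would contradict the same property for $\mathbf R$. Their entries have height $o(n)$ uniformly.

Apply Lemma \ref{lem:conj} to each component of $\rho(R^\times)$, and note that $R^\times$ generates $R$ additively. We obtain $B\in{\rm GL}_r(D)$ such that $\rho'=B\rho B^{-1}$ takes its values in ${\rm M}_r(R\{\tau\})$, with entries of degree at most some $\Delta=o(n)$. Additive polynomials are actual maps, so $\rho'$ makes the space of columns $R^r$ an $R$-module.

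Set $X=B(S^r)$. Then $X\not\approx R^r$. Since $\rho$ has its entries in $A$, we have $\rho'(\lambda)X\approx X$ uniformly for $\lambda\in R^\times$. By Lemma \ref{lem:inv}, $X\approx X_0$ for some submodule $X_0\neq R^r$. The module $R^r/X_0$ has a quotient isomorphic to one of the $F_i$. So there are a ring homomorphism $\sigma_0:R\to\Omega$ and an $\Ff_p$-linear map $\theta:R^r\to\Omega$, of rank $\geq\varepsilon n$, such that
\begin{equation}\label{eq:theta}
\theta(X_0)=0,\qquad\theta\circ\rho'(\lambda)=\sigma_0(\lambda)\,\theta\quad(\lambda\in R).
\end{equation}

\subsubsection{A sparse equation}
Consider the sequences of $\Ff_p$-linear maps $R\to\Omega$, modulo those of rank $o(n)$. They form a right $D$-module. They also form a left $\overline D$-vector space, because a nonzero element of $\Omega\{\tau\}$ of degree $o(n)$ is surjective on $\Omega$ and has a kernel of dimension $o(n)$. Call a class {\it sparse} if it is a finite sum $\sum_ad_a\sigma_a$, where $d_a\in\overline D$ and each $\sigma_a$ is a sequence of ring homomorphisms $R\to\Omega$. For $a\in D$ we have $\sigma a=a^\sigma\sigma$, where $a^\sigma\in\overline D$ is obtained by applying $\sigma$ to the coefficients. So the sparse classes form a right $D$-submodule.

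We claim that the $r$ coordinates of $\theta$ are sparse. The ring $R$ acts through $\rho'$ on the $\Omega$-space $\Hc$ of all $\Ff_p$-linear maps $R^r\to\Omega$. This action is diagonalizable. By \eqref{eq:theta}, $\theta$ lies in the eigenspace $\Hc_0$ of $\sigma_0$. If $\sigma_0$ factors through $F_i$, then $\dim_\Omega\Hc_0$ is the multiplicity of $F_i$ in the module $R^r$, so it is at most $r/\varepsilon$.

For a ring homomorphism $\sigma:R\to\Omega$, let $\Hc(\sigma)\subset\Hc$ be the span of the maps $z\mapsto\sigma((\rho'(\lambda)z)_a)$, for $\lambda\in R$ and $a\leq r$. This space is stable under $R$, and its elements have the form
\begin{equation}\label{eq:cluster}
z\longmapsto\sum_{b=1}^rP_b(\sigma(z_b)),\qquad P_b\in\Omega\{\tau\},\quad\deg P_b\leq\Delta.
\end{equation}
By the linear independence of characters, the spaces $\Hc(\sigma)$ span $\Hc$. Hence the spaces $\Hc(\sigma)\cap\Hc_0$ span $\Hc_0$. So $\theta$ is a sum of at most $r/\varepsilon$ maps of the form \eqref{eq:cluster}. This proves the claim.

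The row $\theta B$ is nonzero and has sparse coordinates. By \eqref{eq:theta}, it has rank $o(n)$ on $S^r$. Compose one of its nonzero coordinates with $E$, which is invertible in $D$. Since $E(V)\lesssim S$, we obtain {\it a nonzero sparse class that has rank $o(n)$ on $V$.}

\subsubsection{End of the proof}
Among all such classes choose $\ell=\sum_{a=1}^ud_a\sigma_a$ with $u$ minimal. Then the $d_a$ are nonzero, the $\sigma_a$ are independent over $\overline D$, and we may assume that $d_1=1$. We have $u\geq2$, because $\sigma_1$ has rank $\geq\varepsilon n$ on $V$ by (V1).

Let $\xi\in\{x,\zeta\}$. By (V2), the class
\[
\ell\,\xi-\sigma_1(\xi)\,\ell=\sum_{a=2}^u\big(d_a\,\sigma_a(\xi)-\sigma_1(\xi)\,d_a\big)\,\sigma_a
\]
has rank $o(n)$ on $V$. It has fewer terms, so it is zero. Thus $d_2\,\sigma_2(\xi)=\sigma_1(\xi)\,d_2$. Let $\nu=o(n)$ be the order of $d_2$. Comparing leading coefficients gives $\sigma_1(\xi)=\sigma_2(\xi)^{p^\nu}$. Since $x$ and $\zeta$ generate the ring $R$, we get $\sigma_1=\tau^\nu\sigma_2$. This contradicts the independence of the $\sigma_a$.\qed

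\section{Proofs of the main results}\label{sec:proofs}

Let $I_h$ denote the space of polynomials of degree $<h$. Recall that a polynomial of degree $\leq N$ has $O(N/\log N)$ distinct prime factors.

\subsection{Proof of Theorem \ref{thm:char}}
We first get rid of the zeros of $\varphi$.

\begin{lemma}\label{lem:sieve}
Let $W$, $f_\pi$ and $\varphi$ be as in Theorem \ref{thm:char}, with no assumption on active primes, and let $h=\lfloor\varepsilon N\rfloor$. For large $N$, there is a coset $u_0+V\subset I_h$ of codimension $O(N/\log N)$ on which $\varphi$ does not vanish.
\end{lemma}

\begin{proof}
The primes with $|\pi|\leq h/4$ have total degree $\leq h/2$. Modulo each of those that divide $W$, fix a residue that is not a root of $f_\pi$. Take $u_0\in I_h$ at random with these residues. For any other $\pi\mid W$, the probability that $f_\pi(u_0)=0$ is at most $d\max(|\pi|^{-1},q^{-h/2})=O(1/N)$. So some $u_0$ satisfies $\varphi(u_0)\neq0$. For each $\pi$ and each root $\beta\in F_\pi$ of $f_\pi$, choose an $\Ff_p$-linear form on $F_\pi$ that does not vanish at $\beta-u_0$. Let $V\subset I_h$ be the common kernel of these forms.
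\end{proof}

Consider a sequence of counterexamples to Theorem \ref{thm:char} with $N\to\infty$. After a translation, $\varphi$ is a nonzero constant on a subspace $V\subset I_h$ of codimension $o(N)$. The factor at a prime that is not active is constant on $V$, so we discard these primes.

Set $\eta=\varepsilon/4$, and call $\pi$ {\it large} if $\deg\pi\geq\eta N$. Group the other primes into products, called {\it blocks}, of degree $\leq2\eta N$, in such a way that all blocks but at most one have degree $\geq\eta N$. If there are large primes, let $W_0$ be their product. Otherwise let $W_0$ be a block of degree $\geq\eta N$. Let $W_1,\ldots,W_b$ be the remaining blocks. Their number is bounded.

For $a=1,\ldots,b$, choose $u_a$ at random in $V_a=V\cap(W_a)$. Set
\[
\widetilde f_\pi(X)=\prod_{\omega\in\{0,1\}^b}f_\pi(X+\omega_1u_1+\cdots+\omega_bu_b)^{(-1)^{\omega_1+\cdots+\omega_b}}.
\]
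These functions have bounded degree, and $\widetilde f_\pi=1$ if $\pi\nmid W_0$. So
\[
\widetilde\varphi(u)=\prod_{\pi\mid W_0}\chi_\pi(\widetilde f_\pi(u))
\]
is a nonzero constant on $V$. The pair $(\chi_\pi,\widetilde f_\pi)$ is active when the $2^b$ translates of the set of roots of $f_\pi$ are disjoint. This has probability $1-o(1)$ as soon as the images of the $V_a$ in $F_\pi$ have sizes tending to infinity. Note that $V_a$ has codimension $o(N)$ in $W_aI_{h-\deg W_a}$, and that $h-\deg W_a\geq2\eta N-1$.
\vskip 1.5mm

\noindent
{\it 1st case: there are large primes.} The image of each $V_a$ modulo a large prime has at least $q^{\eta N-o(N)}$ elements. So the $u_a$ can be chosen to keep one large prime active. The image of $V$ in $R=\Ff_q[x]/(W_0)$ satisfies (V2), and (V1) with $\eta/2$ in place of $\varepsilon$. This contradicts Proposition \ref{prop:key}.
\vskip 1.5mm

\noindent
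{\it 2nd case: $W_0$ is a block.} The images of $V$ and of the $V_a$ in $\Ff_q[x]/(W_0)$ have codimension $o(N)$. So the primes $\pi\mid W_0$ at which some $V_a$ has an image of size $<|\pi|^{1/2}$ have total degree $o(N)$. The same is true of the primes with $|\pi|\leq\sqrt N$. We can thus choose the $u_a$ so that the active primes have total degree $\deg W_0-o(N)$. By \eqref{eq:weil}, every normalized Fourier coefficient of $\widetilde\varphi$ modulo $W_0$ is then at most $q^{-\eta N/2+o(N)}$. But the mean of $\widetilde\varphi$ on the image of $V$ has modulus $1$, and it is a sum of $q^{o(N)}$ Fourier coefficients. This is a contradiction.\qed

\subsection{Proof of Theorem \ref{thm:main}}
Set $\Pi=P_1\cdots P_s$. By (*), each $P_i$ is primitive as a polynomial in $y$. We look for $M$ among the polynomials with a well chosen derivative.

\subsubsection{Choice of the derivative}
Let $\gamma>0$ be small in terms of $p$, $d$ and $\varepsilon$. Let $\nu=\gamma N+O(1)$ be a multiple of $d!$. The geometric components of the curve $P_i=0$ are defined over $\Ff_{q^\nu}$. They have degree $O(N)$, so by Weil's theorem each has $q^\nu+O(N^2q^{\nu/2})$ points over that field. We can therefore choose points $(\alpha_i,\beta_i)\in\Ff_{q^\nu}^2$ with $P_i(\alpha_i,\beta_i)=0$, such that the minimal polynomials $\pi_1,\ldots,\pi_s$ of the $\alpha_i$ are distinct and of degree $\nu$, and such that each $\Pi(\alpha_i,y)$ has only simple roots. Let $y_i(x)$ be the branch of $P_i=0$ through $(\alpha_i,\beta_i)$.

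Since $p$ is odd, there is $r\in\Ff_q[x]$ with
\begin{equation}\label{eq:jet}
r'(\alpha_i)=y_i'(\alpha_i),\qquad r''(\alpha_i)\neq y_i''(\alpha_i)\qquad(i=1,\ldots,s).
\end{equation}
These are conditions modulo $(\pi_1\cdots\pi_s)^3$. We may also require that $\deg r\leq3s\nu+O(1)$ and that $r'$ is not the derivative of a root of $\Pi$ in $\Ff_q(x)^{\rm sep}$.

Then $G_i=\partial_xP_i+r'\,\partial_yP_i$ is coprime to $P_i$. Let $Z_i\subset\overline{\Ff}_q^{\,2}$ be the finite set of common zeros of $P_i$ and $G_i$. It contains $(\alpha_i,\beta_i)$. Let $W_i$ be the squarefree polynomial whose roots are the first coordinates of the points of $Z_i$. It divides the resultant of $P_i$ and $G_i$ in $y$. So $\deg W_1=O(N)$, and $\deg W_i=O_d(\nu)$ for $i\geq2$.

Set $k=\lfloor\varepsilon N/p\rfloor-d$. The $q^d$ polynomials $r+(x^kw)^p$ with $w\in I_d$ are at mutual distance $\geq q^{pk}$. As $q^d>d$, one of them, say $M_0$, is at distance $\geq q^{pk}$ from every root of $\Pi$ in an algebraic closure of $\overline{\Ff}_q((1/x))$. So the degree and the leading coefficient of $P_i(x,M)$ are constant when $M$ ranges over the affine space
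\[
\mathcal A=\{M_0+w\ :\ w\in\overline{\Ff}_q[x],\ \deg w<pk\}.
\]
All elements of $\mathcal A$ have degree $<\varepsilon N$.

\subsubsection{The M\"obius function as a product of characters}
Let $\chi_\pi$ be the quadratic character of $F_\pi$.

\begin{lemma}\label{lem:mobius}
There are signs $c_i$ and monic polynomials $f_{i,\pi}\in F_\pi[X]$ of degree $\leq2pd$, equal to $1$ unless $\pi\mid W_i$, such that
\begin{equation}\label{eq:mobius}
\mu(P_i(x,M_0+u^p))=c_i\prod_\pi\chi_\pi(f_{i,\pi}(u))\qquad(u\in I_k).
\end{equation}
For each $\pi$, the product $\prod_if_{i,\pi}$ does not vanish on all of $F_\pi$. Moreover $f_{i,\pi_i}$ has a root of odd multiplicity that is not a root of any $f_{j,\pi_i}$ with $j\neq i$.
\end{lemma}

\begin{proof}
For $M\in\mathcal A$, let $R_i(M)$ be the product of the values $G_i(\alpha,M(\alpha))$ over the roots $\alpha$ of $P_i(x,M)$, counted with multiplicity. This is a polynomial function on $\mathcal A$, defined over $\Ff_q$. It vanishes exactly on the hyperplanes $M(\alpha)=\beta$ with $(\alpha,\beta)\in Z_i$. So
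\[
R_i(M)=\mathrm{const}\cdot\prod_{(\alpha,\beta)\in Z_i}(M(\alpha)-\beta)^{e(\alpha,\beta)},
\]
with Galois invariant exponents $e(\alpha,\beta)\geq1$.

We claim that $e(\alpha_i,\beta_i)=1$. Take $M$ general on the hyperplane $M(\alpha_i)=\beta_i$, so that it lies on no other one and $M'(\alpha_i)\neq y_i'(\alpha_i)$. For a formal parameter $T$, the polynomial $P_i(x,M+T)$ has a simple root $\alpha_i+cT+\cdots$ with $c\neq0$. Along the branch $y_i$ we have $G_i=(r'-y_i')\,\partial_yP_i$, which has a simple zero at $\alpha_i$ by \eqref{eq:jet}. The other factors of $R_i(M+T)$ do not vanish at $T=0$. This proves the claim.

For $M=M_0+u^p$ we have $M'=r'$, so $G_i(x,M)$ is the derivative of $P_i(x,M)$. Hence $R_i(M)$ is the discriminant of $P_i(x,M)$, up to a nonzero factor independent of $u$. Pellet's formula states that $\mu(F)=(-1)^{\deg F}\chi({\rm disc}\,F)$, where $\chi$ is the quadratic character of $\Ff_q$ (see \cite{Swan}). It gives \eqref{eq:mobius} with
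\[
f_{i,\pi}(X)=\prod_{\beta\,:\,(\alpha,\beta)\in Z_i}(X^p+M_0(\alpha)-\beta)^{\bar e(\alpha,\beta)}.
\]
Here $\alpha$ is a root of $\pi$, we identify $F_\pi$ with $\Ff_q(\alpha)$, and $\bar e\in\{1,2\}$ has the parity of $e$.

If $f_{i,\pi}(u)=0$, then $\pi$ divides $P_i(x,M_0+u^p)$. Since $M_0+u^p$ covers all residues modulo $\pi$ as $u$ ranges over $F_\pi$, the second assertion follows from (*). For the last one, $\beta_i$ gives a root of multiplicity $p$, and $P_j(\alpha_i,\beta_i)\neq0$ for $j\neq i$.
\end{proof}

\subsubsection{End of the proof}
Let $W'$ be the product of the primes dividing $\pi_1W_2\cdots W_s$. It is divisible by all the $\pi_i$, and $\deg W'\leq k/4$ if $\gamma$ is small enough. Let $W''$ be the product of the primes $\pi\nmid W'$ at which $(\chi_\pi,f_{1,\pi})$ is active. Set $W=W'W''$ if $\deg W''\leq k/4$, and $W=W'$ otherwise. In both cases $\deg W\leq k/2$.

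Fix $i$ and take $\pi=\pi_i$. Some value of the sign vector $(\chi_\pi(f_{j,\pi}(u)))_{j\neq i}$ is taken on at least $2^{-s}|\pi|$ residues $u$. By \eqref{eq:weil} and Lemma \ref{lem:mobius}, the sum of $\chi_\pi(f_{i,\pi}(u))$ over these residues is $O(|\pi|^{1/2})$. So there are two residues modulo $\pi_i$ at which all the $s$ local factors are nonzero, and between which only the $i$-th factor changes sign. By the Chinese Remainder Theorem there is thus $u_1$, of degree $<\deg W$, with
\[
c_i\prod_{\pi\mid W}\chi_\pi(f_{i,\pi}(u_1))=e_i\qquad(i=1,\ldots,s).
\]

Take $M=M_0+(u_1+Ww)^p$ with $\deg w<k/2$. By \eqref{eq:mobius}, we have $\mu(P_i(x,M))=e_i$ for $i\geq2$, and $\mu(P_1(x,M))=e_1\varphi(w)$, where
\[
\varphi(w)=\prod_{\pi\mid W_1,\ \pi\nmid W}\chi_\pi\big(f_{1,\pi}(u_1+Ww)\big).
\]
It remains to find $w$ with $\varphi(w)=1$.

If $\deg W''\leq k/4$, all the $f_{1,\pi}$ in this product are squares. So $\varphi$ takes only the values $0$ and $1$, and Lemma \ref{lem:sieve} gives a $w$ with $\varphi(w)\neq0$. If $\deg W''>k/4$, then Theorem \ref{thm:char} applies, because $\deg W_1=O(k)$. It shows that $\varphi$ takes both values $\pm1$.\qed

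\end{document}
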